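# Empirical likelihood and minimax rates for multi-index models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the index space of a regression model with $m$ indices and a link of Hölder smoothness $s>1$. If the covariate density is only known to be bounded away from zero and infinity, we show that the minimax rate is $n^{-1/2}$ for $m\le 2s$ and $n^{-(s+1)/(m+2)+o(1)}$ for $m>2s$. For twice differentiable links, the restriction $m\le4$ in existing root-$n$ results is therefore unavoidable, while the existing rate $n^{-2/m}$ for $m>4$ improves to $n^{-3/(m+2)}$. If the covariate density has smoothness $\beta$, root-$n$ estimation is possible exactly when $m\le2(s+\beta)$. The upper bounds are attained by a maximum empirical likelihood estimator that uses different bandwidths for the link and its derivatives. The same likelihood gives chi-squared confidence regions in every dimension.

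## 1. Introduction

The subject of this paper is the multi-index model
$$
Y=g(B^TX)+\varepsilon ,\qquad E(\varepsilon\mid X)=0. \tag{1.1}
$$
Here $X\in\mathbb R^p$, the link $g:\mathbb R^m\to\mathbb R$ is unknown, and $B$ is an unknown $p\times m$ matrix with orthonormal columns. The integers $1\le m<p$ are fixed and known. Only the column space of $B$ can be identified, so the parameter of interest is the projector $\Pi=BB^T$.

For $m=1$, (1.1) is the single-index model (Härdle, Hall and Ichimura [6]). In general, the range of $\Pi$ is the central mean subspace of Cook and Li [2]. It can be estimated at the root-$n$ rate under a linearity condition on the design (Li [10]), or with a known design density (Yuan, Xu, Kpotufe and Hsu [19]). Root-$n$ estimation is also possible under smoothness conditions that grow with the dimension (Ichimura and Lee [9], Ma and Zhu [11]).

With fixed smoothness and a general design, the known results depend on $m$. Local smoothing procedures were proposed by Xia, Tong, Li and Zhu [16] and by Hristache, Juditsky, Polzehl and Spokoiny [8], the latter with a root-$n$ theory for $m\le3$. For twice differentiable links and deterministic designs, Dalalyan, Juditsky and Spokoiny [3] reached $n^{-1/2}$ for $m\le4$ and $n^{-2/m}$ for $m>4$, up to logarithms. We know of no better rate for random designs with a merely bounded density. To our knowledge, it has remained open whether the barrier at $m=4$ is real for such designs, and what the best rate is beyond it.

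We answer both questions. Our empirical likelihood follows that of Xue and Wang [17] for single-index varying-coefficient models. They insert local estimates of the link and of its derivative into an empirical likelihood for the index. The link is undersmoothed, and the derivative receives a larger bandwidth of its own. Our estimator also uses separate bandwidths. The level of the link is taken from a single neighbour, at a distance below the typical spacing of the data, and slopes are taken from wider neighbourhoods. The resulting estimator has the rate $n^{-\min\{1/2,(s+1)/(m+2)\}}$. We prove that no estimator has a better exponent.

Several ingredients have precedents. Differencing in partially linear models is used by Yatchew [18], and the product form of the bias appears in Donald and Newey [5]. Zhu and Xue [20] centre the covariate to obtain a chi-squared limit. Unusually close pairs were used for variance estimation by Robins, Li, Tchetgen and van der Vaart [13] and by Shen, Gao, Witten and Han [15]. For that problem, a two-scale contrast is due to Dobriban, Mukherjee, Robins and Wang [4], and lower bounds that match moments through a random design density are due to Aronow and Lopatto [1]. We borrow both strategies. These two preprints are cited from memory, and no result from them is used. The proof of Theorem 4 adapts the mixtures of Robins, Tchetgen Tchetgen, Li and van der Vaart [14].

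The additional difficulty in (1.1) is that the parameter lies inside the unknown function. A perturbation of the link that hides a change of $\Pi$ is itself moved by that change. We handle this with a finite cascade of perturbations, each absorbing the movement of the previous one.

Section 2 constructs the estimator and the confidence region. Section 3 gives the lower bounds, and Section 4 compares the rates numerically. All proofs are in the Appendices.

## 2. Estimated empirical likelihood

### 2.1. Methodology

Let $(X_i,Y_i)$, $1\le i\le n$, be independent observations from (1.1), and put $F(x)=g(B^Tx)$. Let $s>1$ and $\beta\ge0$ be the smoothness of the link and of the design density. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the Frobenius norm.

Suppose that $AA^T$ is a preliminary estimate of $\Pi$. Complete $A$ to an orthogonal matrix $(A,A_\perp)$, and set $U=A^TX$ and $Z=A_\perp^TX$. For an $m\times(p-m)$ matrix $\Theta$, put $\theta=\operatorname{vec}\Theta\in\mathbb R^q$, where $q=m(p-m)$. Let $\Pi(\theta)$ be the projector onto the columns of $A+A_\perp\Theta^T$. This map is injective and Lipschitz. If $AA^T$ is close to $\Pi$, then $\Pi=\Pi(\theta_0)$ for some $\theta_0$, and
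$$
F(X)=G(U+\Theta_0Z),\qquad G(u)=F(Au). \tag{2.1}
$$
With $G$ known, a natural estimating function would be the residual multiplied by $\operatorname{vec}\{\nabla G(U)Z^T\}$. We now replace its unknown parts by estimates.

Put
$$
s_0=\min(s,2)-1,\qquad \kappa_0=\frac{s_0}{2p+5},\qquad M=1+\Bigl\lceil\frac1{2\kappa_0s_0}\Bigr\rceil .
$$
Divide the sample into blocks $0,\dots,M$, each of size $\lfloor n/(M+1)\rfloor$.

**The gradient.** Partition $\mathbb R^p$ into cubes of side $b=n^{-1/(2p+5)}$. Using block 0, fit an affine function by least squares in each cube, and call its slope $\widehat{\nabla F}(x)$. Let $\hat\Pi_0$ project onto the $m$ leading eigenvectors of $\int_{|x|\le3/2}\widehat{\nabla F}\,\widehat{\nabla F}^Tdx$.

**The link.** Given $\hat\Pi_{j-1}=AA^T$, retain the observations of block $j$ with $|Z_i|\le1$. Take two bandwidths
$$
h=n^{-1/m},\qquad \delta=\tau h,\qquad 0<\tau\le1 .
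$$
A *cell* is a cube of the grid of side $h$ in $\mathbb R^m$ that lies in the unit ball. Let $k_0=\lceil\max(s,\beta)\rceil-1$, and let $J$ be the dimension of the space of polynomials of degree at most $k_0$ on $\mathbb R^m$.

A tuple $(i,i',i_1,\dots,i_J)$ of distinct retained observations whose $U$-values lie in a cell $Q$ is *admissible* if both of the following hold:

- $|U_i-U_{i'}|\le\delta$;
- the points $U_{i_1},\dots,U_{i_J}$ have a Lagrange basis $P_1,\dots,P_J$ of degree at most $k_0$ with $\sup_Q|\nabla P_l|\le C_1/h$.

Here $C_1=C_1(m,k_0)$ is fixed so large that the second requirement holds on a nonempty open set of configurations in the rescaled cell.

Call a cell *usable* if it has an admissible tuple, and select the lexicographically first one. For any values $V_i$, define
$$
D_QV=V_i-V_{i'}-\sum_{l=1}^J\{P_l(U_i)-P_l(U_{i'})\}V_{i_l}. \tag{2.2}
$$
Thus $D_QY$ is the residual of $Y_i$ from a fit whose level uses the bandwidth $\delta$ and whose slope uses the bandwidth $h$.

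**The likelihood.** Let $u_Q$ be the centre of $Q$, and put
$$
v_Q=A^T\widehat{\nabla F}(Au_Q),\qquad W_Q=\operatorname{vec}\{v_Q(D_QZ)^T\},\qquad
\hat\eta_Q(\theta)=W_Q(D_QY-\theta^TW_Q).
$$
With $Q$ running over the $N$ usable cells, the estimated empirical log-likelihood ratio is
$$
\hat l(\theta)=-2\log\max\Bigl\{\prod_Q Np_Q:\ p_Q\ge0,\ \sum_Qp_Q=1,\ \sum_Qp_Q\hat\eta_Q(\theta)=0\Bigr\}.
$$
Its dual form (Owen [12]) is
$$
\hat l(\theta)=2\sup_\lambda\sum_Q\log\{1+\lambda^T\hat\eta_Q(\theta)\}. \tag{2.3}
$$
The likelihood is maximized at
$$
\hat\theta=\Bigl(\sum_QW_QW_Q^T\Bigr)^{-1}\sum_QW_QD_QY ,
$$
and we put $\hat\Pi_j=\Pi(\hat\theta)$. Throughout, a least squares coefficient is set to zero if its matrix is singular. The final estimator is $\hat\Pi=\hat\Pi_M$.

### 2.2. Asymptotic properties

The norm of $C^t$ bounds the derivatives up to order $\lceil t\rceil-1$, and the Hölder constant of order $t-\lceil t\rceil+1$ of the highest ones. For a constant $C_0$, let $\mathcal P$ be the class of laws satisfying (1.1) and the following conditions.

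- **(C1)** The density $f$ of $X$ satisfies $C_0^{-1}\le f\le C_0$ on $\mathcal X=\{|x|\le2\}$. If $\beta>0$, then also $\|f\|_{C^\beta(\mathcal X)}\le C_0$.
- **(C2)** $\|g\|_{C^s(\mathbb R^m)}\le C_0$.
- **(C3)** $\int_{|u|\le1}\nabla g\nabla g^Tdu\succeq C_0^{-1}I_m$.
- **(C4)** $E(\varepsilon^2\mid X)\ge C_0^{-1}$ and $E(\varepsilon^4\mid X)\le C_0$.

**Remark 1.** For $\beta=0$, condition (C1) does not require the density to be continuous. Nothing is assumed about it outside $\mathcal X$. Condition (C3) says that all $m$ indices matter, and (C4) permits heteroscedastic errors.

Write $\bar\beta=\min(\beta,1)$, and define
$$
r=\min\Bigl\{\frac12,\ \frac{s+\beta+1+\bar\beta}{m+2+2\bar\beta}\Bigr\},\qquad
\tau_*=n^{-(1-2r)/m},\qquad \rho_n=(n\tau^m)^{-1/2}.
$$
All statements involving $O_P$ and $o_P$ are uniform over $\mathcal P$. The first theorem gives the rate of the estimator.

**Theorem 1.** *Assume (C1)–(C4) and $\tau_*/\log n\le\tau\le\tau_*$. Then $\|\hat\Pi-\Pi\|=O_P(\rho_n)$. In particular, the choice $\tau=\tau_*$ gives*
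$$
\|\hat\Pi-\Pi\|=O_P(n^{-r}).
$$

For inference, take $\hat l$ and $\Pi(\cdot)$ from the last block, and set
$$
\mathcal R(\alpha)=\{\Pi(\theta):\hat l(\theta)\le\chi^2_q(1-\alpha)\}.
$$
Since the contrast (2.2) is applied to the covariate as well as to the response, the limit has no unknown weights.

**Theorem 2.** *Under the conditions of Theorem 1, suppose that either $m<2(s+\beta)$ or $\tau=o(\tau_*)$. Then*
$$
\hat l(\theta_0)\xrightarrow{D}\chi_q^2\qquad\text{and}\qquad P\{\Pi\in\mathcal R(\alpha)\}\to1-\alpha ,
$$
*uniformly over $\mathcal P$. The diameter of $\mathcal R(\alpha)$ is $O_P(\rho_n)$.*

## 3. Minimax lower bounds

In this section $C_0$ exceeds a constant depending on $p,m,s,\beta$, and infima run over all estimators $\tilde\Pi$. Both theorems hold even if $\varepsilon$ is known to be standard normal and independent of $X$.

Our main result shows that the exponent in Theorem 1 is optimal for bounded design densities.

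**Theorem 3.** *Let $\beta=0$ and $m>2s$. For every $\epsilon>0$,*
$$
\liminf_{n\to\infty}\ \inf_{\tilde\Pi}\ \sup_{P\in\mathcal P}P\bigl\{\|\tilde\Pi-\Pi\|\ge n^{-(s+1)/(m+2)-\epsilon}\bigr\}\ge\frac12 .
$$

For smoother densities, Theorem 1 covers every case in which the root-$n$ rate is possible.

**Theorem 4.** *Let $\beta>0$ and $m>2(s+\beta)$. There is an $\epsilon>0$ such that*
$$
\liminf_{n\to\infty}\ \inf_{\tilde\Pi}\ \sup_{P\in\mathcal P}P\bigl\{\|\tilde\Pi-\Pi\|\ge n^{-1/2+\epsilon}\bigr\}\ge\frac12 .
$$

To combine the bounds, let $R_n^*$ be the infimum of those $t$ for which some estimator satisfies $\sup_{\mathcal P}P(\|\tilde\Pi-\Pi\|>t)\le1/4$.

**Corollary 1.** *For every $s>1$ and $\beta\ge0$, we have $R_n^*\asymp n^{-1/2}$ if and only if $m\le2(s+\beta)$. For $\beta=0$,*
$$
\lim_{n\to\infty}\frac{\log R_n^*}{\log n}=-\min\Bigl\{\frac12,\ \frac{s+1}{m+2}\Bigr\}.
$$

**Remark 2.** The improvement on $n^{-s/m}$ uses the randomness of the design. Suppose that the points $B^TX_i$ were separated by $cn^{-1/m}$. Adding one bump to $g$ at each point would then reproduce exactly the effect of tilting $B$ by an angle of order $n^{-s/m}$. A random design has much closer pairs, and (2.2) exploits them. Theorem 3 shows that no other feature of the design improves the exponent further.

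**Remark 3.** Two finer questions are not settled here. For $\beta=0$ and $m>2s$, a factor $n^{o(1)}$ separates our bounds. For $\beta>0$ and $m>2(s+\beta)$, we do not claim that $r$ is the optimal exponent.

## 4. Numerical comparison

### 4.1. Bandwidth selection

If $m\le2(s+\beta)$, Theorem 1 allows $\delta=h$. Otherwise $\delta$ is polynomially smaller than $h$. For $\beta=0$, the contrast has bias of order $\delta h^{s-1}$, and there are about $n^2\delta^m$ usable cells. Balancing bias and standard deviation gives
$$
\delta=n^{-2(m+1-s)/\{m(m+2)\}} .
$$
Theorem 2 requires only that this value be reduced by a factor tending to zero, which may do so arbitrarily slowly.

### 4.2. Exponents for twice differentiable links

The table lists the exponent of $1/n$ when $s=2$. The second row is minimax, as is every entry $1/2$ in the last two rows.

| $m$ | $\le4$ | 5 | 6 | 8 | 10 | 20 |
|---|---|---|---|---|---|---|
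| Bound of [3], up to logarithms | 1/2 | 2/5 | 1/3 | 1/4 | 1/5 | 1/10 |
| Theorem 1, $\beta=0$ | 1/2 | 3/7 | 3/8 | 3/10 | 1/4 | 3/22 |
| Theorem 1, $\beta=1$ | 1/2 | 1/2 | 1/2 | 5/12 | 5/14 | 5/24 |
| Theorem 1, $\beta=2$ | 1/2 | 1/2 | 1/2 | 1/2 | 3/7 | 1/4 |

These are theoretical values, and no simulation is reported. The procedure splits the sample and keeps one contrast per cell, so we make no claim of efficiency in the constants.

## Appendices

Appendix A states five lemmas and derives the theorems from them. Appendix B proves the lemmas. The letters $c$ and $C$ denote positive constants that do not depend on $n$ or on the law in $\mathcal P$.

## Appendix A: Proofs of theorems

The upper bounds rest on two lemmas.

**Lemma 1.** *With probability tending to one,*
$$
\sup_{|x|\le3/2}|\widehat{\nabla F}(x)-\nabla F(x)|\le Cn^{-\kappa_0},\qquad \|\hat\Pi_0-\Pi\|\le Cn^{-\kappa_0}. \tag{A.1}
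$$

**Lemma 2.** *Consider one update, conditionally on the earlier blocks. Suppose that the first bound in (A.1) holds, that $\|AA^T-\Pi\|\le Cn^{-\kappa_0}$, and that $n\tau^m\to\infty$. Then $|\theta_0|\le C\|AA^T-\Pi\|$ and $|W_Q|\le C$. With probability tending to one,*
$$
cn\tau^m\le N\le Cn\tau^m,\qquad \sum_QW_QW_Q^T\succeq cNI_q. \tag{A.2}
$$
*Moreover, $\hat\eta_Q(\theta_0)=W_QD_Q\varepsilon+r_Q$, where $\max_Q|r_Q|=o(1)$ and*
$$
\Bigl|\frac1N\sum_Qr_Q\Bigr|\le Cb_n+Cn^{-\kappa_0s_0}|\theta_0|+o_P(\rho_n),\qquad b_n=h^{s+\beta}\tau^{1+\bar\beta}. \tag{A.3}
$$

We next describe the priors for the lower bounds. In Lemmas 3–5 and Theorems 3–4, $h$ is a free scale. The tilt $\vartheta>0$ satisfies $\vartheta/h\to0$.

Let $u$ be the first $m$ coordinates of $x$, and let $z$ be the next one. We compare regression functions of the forms $G(u)$ and $G(u+\vartheta ze_1)$. Their projectors are at distance $\sqrt2\,\vartheta/\sqrt{1+\vartheta^2}\ge\vartheta$.

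Fix a smooth, compactly supported $G_0$ that equals $|u|^2/2$ for $|u|\le3$. Fix a smooth $\psi$, supported in $(-1,1)^m$, whose integer translates sum to one. For $o\in\mathbb Z^m$, introduce the local coordinate $t=u/h-o$ and the *patch*
$$
\mathcal S=\{x\in\mathcal X:t\in(-2,2)^m\}.
$$
There are $O(h^{-m})$ nonempty patches. Colour them by $o$ modulo 4, so that patches of the same colour are disjoint. The functions
$$
E_0(x)=\psi(t)\{G_0(u+\vartheta ze_1)-G_0(u)\}
$$
are $O(\vartheta)$, and their sum over the patches is $G_0(u+\vartheta ze_1)-G_0(u)$.

Choose $\eta>0$ with $(1\pm\eta)^{4^m}\in[1/2,2]$. For each patch and each $\nu\in\{0,1\}$, we shall specify a law $\mathbb P_\nu$ of a pair $(\omega,\gamma)$:

- $\omega$ takes values in $[1-\eta,1+\eta]$ on $\mathcal S$ and equals 1 elsewhere;
- $\gamma$ is a function of $u$, supported where $t$ lies in a fixed compact subset of $(-2,2)^m$.

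Put
$$
R_0(x)=\gamma(u),\qquad R_1(x)=E_0(x)+\gamma(u+\vartheta ze_1).
$$
Both vanish on $\mathcal X\setminus\mathcal S$ for large $n$.

Under prior $\nu$, the pairs are drawn independently over the patches. The design density is proportional to $\prod\omega$ on $\mathcal X$, the regression function is $G_0(u)+\sum R_\nu(x)$, and the errors are standard normal. With $G=G_0+\sum\gamma$, the regression function is $G(u)$ under prior 0 and $G(u+\vartheta ze_1)$ under prior 1.

Let $\varphi$ be the standard normal density, and put $\bar\varphi(y)=\varphi(y)e^{2|y|}$. For $|R|\le1$, the function $\varphi(y-R)$ and its first three derivatives in $R$ are bounded by $C\bar\varphi(y)$. For $0\le j\le k$, define
$$
M_\nu^{k,j}(x,y)=\mathbb E_\nu\Bigl[\prod_{i\le k}\omega(x_i)\prod_{i\le j}\varphi\{y_i-R_\nu(x_i)\}\Bigr].
$$

**Lemma 3.** *Fix $K\ge1$, and let $\mu=nh^m\le1$. Suppose that both priors are supported on $\mathcal P$ and that $|R_\nu|\le1$. Suppose also that in every patch, for $1\le k\le K$ and $0\le j\le k$,*
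$$
|M_0^{k,j}-M_1^{k,j}|\le\Delta_k(x)\prod_{i\le j}\bar\varphi(y_i),\qquad h^{-mk}\int_{\mathcal S^k}\Delta_k^2\le d_k^2 .
$$
*If*
$$
n\sum_{k=1}^K\mu^{k-1}d_k^2+n\mu^K\to0, \tag{A.4}
$$
*then $\liminf_n\inf_{\tilde\Pi}\sup_{\mathcal P}P(\|\tilde\Pi-\Pi\|\ge\vartheta/2)\ge1/2$.*

To build the priors, let $\Xi$ be a Euclidean cube. Let $\mathcal A_k$ consist of the functions on $\Xi\times\mathcal S^k$ of the form
$$
H(\xi,x_1,\dots,x_k)=\sum_{l=1}^\infty c_lf_{l0}(\xi)\prod_{i=1}^kf_{li}(x_i),
$$
with measurable $|f_{li}|\le1$ and $\sum|c_l|<\infty$. Let $\|H\|_*$ be the infimum of $\sum|c_l|$ over such representations. This norm is complete and submultiplicative, and it dominates the supremum norm. For a function of only one of $\xi,x_1,\dots,x_k$, it equals the supremum norm.

**Lemma 4.** *Fix $k\ge1$ and $0<\kappa<1/2$, and let $T\ge1$. For $x_1,\dots,x_k\in\mathcal S$ with local coordinates $t_1,\dots,t_k$, there are polynomials $L_1,\dots,L_k$ on $\mathbb R^m$ of degree at most $k-1$ such that:*

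1. *permuting the points permutes the polynomials in the same way;*
2. *each coefficient, as a function of $(x_1,\dots,x_k)$, has $\|\cdot\|_*\le CT^{1/2+\kappa}$;*
3. *$L_i(t_j)=0$ for $j\ne i$, and $L_i(t_i)=1-\epsilon_i$, where $0\le\epsilon_i\le1$ and*
$$
h^{-mk}\int_{\mathcal S^k}\epsilon_i\le CT^{-m/2+\kappa}.
$$

**Lemma 5.** *There is a $c_0=c_0(K,\eta)>0$ with the following property. Let $\Lambda_k\in\mathcal A_k$, $1\le k\le K$, be symmetric in $x_1,\dots,x_k$, with $\|\Lambda_k-1\|_*\le c_0$. Then there are functions $\omega_l:\mathcal S\to[1-\eta,1+\eta]$ and probability sequences $(\pi_l)$ and $(\pi_l(\xi))$, the latter measurable in $\xi\in\Xi$, such that*
$$
\sum_l\pi_l(\xi)\prod_{i\le k}\omega_l(x_i)=\Lambda_k(\xi,x)\sum_l\pi_l\prod_{i\le k}\omega_l(x_i),\qquad1\le k\le K. \tag{A.5}
$$

**Proof of Theorem 1.** We have
$$
b_n/\rho_n=n^{1/2-(s+\beta)/m}\tau^{1+\bar\beta+m/2}. \tag{A.6}
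$$
At $\tau=\tau_*$, this ratio equals one if $m\ge2(s+\beta)$, and tends to zero otherwise. Hence $b_n\le\rho_n$. Also $\rho_n=o(n^{-\kappa_0})$, because $r>\kappa_0$.

Given the covariates and the earlier blocks, the vectors $W_QD_Q\varepsilon$ are independent and centred, with bounded variances. Their sum is therefore $O_P(\sqrt N)$. Since
$$
\hat\theta-\theta_0=\Bigl(\sum_Q W_QW_Q^T\Bigr)^{-1}\sum_Q\hat\eta_Q(\theta_0),
$$
Lemma 2 gives
$$
\|\hat\Pi_j-\Pi\|\le Cn^{-\kappa_0s_0}\|\hat\Pi_{j-1}-\Pi\|+O_P(\rho_n).
$$
By Lemma 1 and induction, the hypotheses of Lemma 2 hold at every step with probability tending to one, and
$$
\|\hat\Pi_j-\Pi\|=O_P(\rho_n+n^{-\kappa_0-j\kappa_0s_0}).
$$
As $(M-1)\kappa_0s_0\ge1/2$ and $\rho_n\ge n^{-1/2}$, this is $O_P(\rho_n)$ for both $j=M-1$ and $j=M$. ∎

**Proof of Theorem 2.** It suffices to argue along an arbitrary sequence of laws in $\mathcal P$. In the last block, $|\theta_0|=O_P(\rho_n)$ by the preceding proof, and $b_n=o(\rho_n)$ by (A.6). Write $\hat\eta_Q=\hat\eta_Q(\theta_0)$. Then (A.3) yields
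$$
S_n:=N^{-1/2}\sum_Q\hat\eta_Q=N^{-1/2}\sum_QW_QD_Q\varepsilon+o_P(1).
$$

Condition on the covariates and the earlier blocks, and let $V_n$ be the conditional covariance of the last sum. By (A.2) and (C4), its eigenvalues lie in $[c,C]$ with probability tending to one. The summands are independent and have bounded fourth moments. Lyapunov's theorem and Markov's inequality therefore give
$$
V_n^{-1/2}S_n\xrightarrow{D}N(0,I_q),\qquad
\frac1N\sum_Q\hat\eta_Q\hat\eta_Q^T=V_n+o_P(1),\qquad
\max_Q|\hat\eta_Q|=O_P(N^{1/4}).
$$

We now use the dual argument of Hjort, McKeague and Van Keilegom [7]. Uniformly for $|\lambda|\le N^{-1/3}$,
$$
\sum_Q\log(1+\lambda^T\hat\eta_Q)=\sqrt N\lambda^TS_n-\tfrac12N\lambda^TV_n\lambda\{1+o_P(1)\}.
$$
With probability tending to one, this is negative on the boundary of the ball. By concavity, the global maximum then lies inside it. Thus $\hat l(\theta_0)=S_n^TV_n^{-1}S_n+o_P(1)$, which proves the limit law and the coverage statement.

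For the diameter, let $d=|\theta-\theta_0|>0$, and insert
$$
\lambda=-\frac{\theta-\theta_0}{\sqrt N\,d(1+d)}
$$
in (2.3). Then $|\lambda^T\hat\eta_Q(\theta)|\le(|\hat\eta_Q|+C)/\sqrt N$. Using $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, together with (A.2), we obtain
$$
\hat l(\theta)\ge c\sqrt N\frac d{1+d}-O_P(1),
$$
uniformly in $\theta$. Hence $d=O_P(N^{-1/2})$ uniformly over the confidence region. ∎

**Proof of Theorem 3.** Fix an integer $K\ge3$, put $\kappa=1/K$, and choose
$$
h=n^{-(1+2\kappa)/m},\qquad T=n^{2(m-2s)/\{m(m+2)\}},\qquad\vartheta=h^sT^{-1/2-2\kappa}.
$$
Then $\mu=n^{-2\kappa}$, and
$$
n\mu^K=n^{-1},\qquad n\vartheta^2T^{-m/2+\kappa}\le T^{-3\kappa},\qquad\vartheta\ge n^{-(s+1)/(m+2)-3\kappa}. \tag{A.7}
$$
Constants in this proof may depend on $K$. We work in one patch.

*Step 1: the link.* Put $\bar\ell=\lceil m/(s-1)\rceil$. Take smooth cutoffs $\chi_1,\dots,\chi_{\bar\ell}$ supported in $(-2,2)^m$, such that $\chi_1=1$ on $[-1,1]^m$ and $\chi_{\ell+1}=1$ on a neighbourhood of the support of $\chi_\ell$. Define
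$$
\gamma_\xi(u)=\sum_{\ell=1}^{\bar\ell}a_\ell\chi_\ell(t)P_{\xi_\ell}(t),\qquad a_\ell=\frac{h^{1+\ell(s-1)}}{\log^2n}.
$$
Here $P_{\xi_\ell}$ is the polynomial of degree at most $K-1$ with coefficient vector $\xi_\ell$. Let $\Xi$ be the cube on which all coordinates of $\xi=(\xi_1,\dots,\xi_{\bar\ell})$ have absolute value at most $\log n$.

On $\Xi$, the derivatives of $\gamma_\xi$ of order $j$ are $O(h^{s-j}/\log n)$. The patches have bounded overlap, so $\|\sum\gamma\|_{C^s}\to0$. Hence all the models constructed below belong to $\mathcal P$ for large $n$, with a $C_0$ that does not depend on $K$. Also $|R_\nu|\le1$.

The tilt moves the $\ell$th layer by
$$
E_\ell(x)=a_\ell\bigl\{(\chi_\ell P_{\xi_\ell})(t+\vartheta ze_1/h)-(\chi_\ell P_{\xi_\ell})(t)\bigr\}.
$$
This is linear in $\xi_\ell$, with coefficients bounded by $Ca_\ell\vartheta/h$. We have
$$
R_1(x;\xi)=\gamma_\xi(u)+\sum_{\ell=0}^{\bar\ell}E_\ell(x).
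$$
Since $\vartheta/h\to0$, we also have $\chi_{\ell+1}E_\ell=E_\ell$ for $0\le\ell<\bar\ell$ and large $n$.

*Step 2: absorbing the movement.* Fix $x_1,\dots,x_k\in\mathcal S$ with $k\le K$. Define $\xi'$ from $\xi$ by
$$
P_{\xi'_\ell}=P_{\xi_\ell}+a_\ell^{-1}\sum_{i=1}^kE_{\ell-1}(x_i)L_i,\qquad1\le\ell\le\bar\ell. \tag{A.8}
$$
By Lemma 4,
$$
\gamma_{\xi'}(u_i)=\gamma_\xi(u_i)+(1-\epsilon_i)\sum_{\ell=0}^{\bar\ell-1}E_\ell(x_i).
$$
Since $a_\ell\le h$ and $a_{\bar\ell}/h\le n^{-1}$, it follows that
$$
|R_1(x_i;\xi)-R_0(x_i;\xi')|\le C(1+|\xi|)(\vartheta\epsilon_i+n^{-1}). \tag{A.9}
$$

*Step 3: the cost of the substitution.* Equation (A.8) has the form
$$
\xi'=\xi+S(x)\xi+v(x),
$$
where $S$ is strictly block lower triangular. The function $E_0/a_1$ and the coefficients of $E_{\ell-1}/a_\ell$ are bounded by $C\vartheta h^{-s}\log^2n$. By Lemma 4, every entry of $S$ and $v$ therefore satisfies
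$$
\|\cdot\|_*\le C\vartheta h^{-s}T^{1/2+\kappa}\log^2n=CT^{-\kappa}\log^2n .
$$
The substitution has determinant one, and its inverse is
$$
\xi=\sum_{j<\bar\ell}(-S)^j(\xi'-v)=:\xi'+\zeta(\xi',x).
$$
On $\Xi\times\mathcal S^k$, the coordinates of $\zeta$ have $\|\cdot\|_*\le CT^{-\kappa}\log^3n$.

If $\xi$ is standard normal, the density of $\xi'$ relative to the standard normal law is
$$
\Lambda_k(\xi',x)=\exp(-\xi'^T\zeta-|\zeta|^2/2).
$$
This function is symmetric in the points. The exponential series gives
$$
\|\Lambda_k-1\|_*\le CT^{-\kappa}\log^4n\to0 .
$$
Thus Lemma 5 applies for large $n$.

*Step 4: the priors.* Under both $\mathbb P_0$ and $\mathbb P_1$, let $\gamma=\gamma_\xi$, where $\xi$ is standard normal conditioned on $\Xi$. Given $\xi$, choose $\omega=\omega_l$ with probability $\pi_l(\xi)$ under $\mathbb P_0$, and with probability $\pi_l$ under $\mathbb P_1$.

Now let $\xi$ be an unconditioned standard normal vector, and let $\xi'$ be given by (A.8). Put
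$$
\Omega(x)=\frac{\sum_l\pi_l\prod_{i\le k}\omega_l(x_i)}{P(\xi\in\Xi)}\le C.
$$
By (A.5) and the definition of $\Lambda_k$,
$$
\begin{aligned}
M_0^{k,j}&=\Omega(x)\,E\Bigl[1\{\xi'\in\Xi\}\prod_{i\le j}\varphi\{y_i-R_0(x_i;\xi')\}\Bigr],\\
M_1^{k,j}&=\Omega(x)\,E\Bigl[1\{\xi\in\Xi\}\prod_{i\le j}\varphi\{y_i-R_1(x_i;\xi)\}\Bigr].
\end{aligned}
$$
Since $S$ and $v$ tend to zero uniformly, both indicators equal one when $|\xi|_\infty\le(\log n)/2$. This fails with probability $O(n^{-1})$. When both indicators equal one, we apply (A.9) and the mean value theorem. Hence we may take
$$
\Delta_k=C\Bigl(\vartheta\sum_{i\le k}\epsilon_i+n^{-1}\Bigr),\qquad d_k^2=C(\vartheta^2T^{-m/2+\kappa}+n^{-2}).
$$
Condition (A.4) follows from (A.7). Lemma 3 completes the proof once $K$ is chosen with $3\kappa<\epsilon$. ∎

**Proof of Theorem 4.** Fix $0<\kappa<\min\{m/2-s-\beta,\ s-1\}$, and put
$$
h=n^{-1/(m-3\kappa/2)},\qquad\vartheta=h^{m/2-\kappa},\qquad a=\vartheta h^{-\beta}\le h^s.
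$$
Then $\mu=h^{3\kappa/2}$ and $n\vartheta^2=h^{-\kappa/2}$.

Let $\sigma_0,\sigma_1$ be independent random signs, and let $\chi_1$ be as above. Under $\mathbb P_\nu$, take
$$
\gamma(u)=\sigma_0\,a\,u_1\psi(t),\qquad\omega(x)=1+\sigma_\nu h^\beta z\chi_1(t),
$$
where $u_1$ denotes the first coordinate of $u$. The functions $\sum\gamma$ and $\prod\omega$ are bounded in $C^s$ and $C^\beta$, respectively, and the gradient of $\sum\gamma$ tends to zero uniformly. So the models belong to $\mathcal P$. Moreover,
$$
R_1-R_0=\vartheta zu_1\psi(t)+O(\vartheta h^{s-1}). \tag{A.10}
$$

Replacing $R_1$ by $R_0$ changes $M_1^{k,j}$ by at most $C\vartheta\prod\bar\varphi(y_i)$. After this replacement, $M_0^{k,j}-M_1^{k,j}$ is the covariance of two functions of one random sign. Their oscillations are $O(h^\beta)$ and $O(a)\prod\bar\varphi(y_i)$. As $ah^\beta=\vartheta$, we may take $d_k=C\vartheta$ for every fixed $k$.

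For $k=1$ there is further cancellation. We have $M_0^{1,0}=M_1^{1,0}=1$. Taylor's formula, (A.10) and $\chi_1\psi=\psi$ show that, for both values of $\nu$,
$$
M_\nu^{1,1}=E\varphi(y-R_0)-\vartheta zu_1\psi(t)\varphi'(y)+O(\vartheta h^{s-1})\bar\varphi(y).
$$
Thus we may take $d_1=C\vartheta h^{s-1}$.

The first term of (A.4) is then $O(h^{2(s-1)-\kappa/2}+h^\kappa)$, and the second tends to zero for a sufficiently large fixed $K$. Since $\vartheta=n^{-1/2}h^{-\kappa/4}$, Lemma 3 gives the result. ∎

**Proof of Corollary 1.** Take the uniform design on $\mathcal X$, standard normal errors, and the two regression functions $G_0(u)$ and $G_0(u+\vartheta ze_1)$. The Kullback–Leibler divergence between the two samples is at most $Cn\vartheta^2$. Choosing $\vartheta=cn^{-1/2}$ with $c$ small, Pinsker's inequality shows that $R_n^*$ is at least a constant multiple of $n^{-1/2}$. The remaining assertions follow from Theorems 1, 3 and 4. ∎

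## Appendix B: Proofs of lemmas

**Proof of Lemma 1.** Consider a cube with centre $x_0$ that meets $\{|x|\le3/2\}$. It lies in $\mathcal X$ for large $n$. For observations in this cube, put $w_i=(1,(X_i-x_0)^T/b)^T$.

By (C1), the mean of $(nb^p)^{-1}\sum w_iw_i^T$ has eigenvalues in $[c,C]$. The entries of this matrix, and of the centred vector $(nb^p)^{-1}\sum w_i\varepsilon_i$, have variances at most $C/(nb^p)$. By Chebyshev's inequality and a union bound over the $O(b^{-p})$ cubes, all these entries are within $b^2$ of their means, except with probability
$$
O(n^{-1}b^{-2p-4})=O(b).
$$
On each cube, $F$ differs from its affine Taylor polynomial by $O(b^{1+s_0})$. The fitted slope therefore has error $O(b^{s_0}+b)=O(n^{-\kappa_0})$.

The ball $\{|x|\le3/2\}$ contains $\{|B^Tx|\le1,\ |(I-\Pi)x|\le1\}$. By (C3), the matrix $\int_{|x|\le3/2}\nabla F\nabla F^T$ has the same range as $\Pi$, and its nonzero eigenvalues are at least $c$. Its estimate has error $O(n^{-\kappa_0})$. The Davis–Kahan inequality gives the second bound. ∎

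**Proof of Lemma 2.** We have $\Theta_0^T=A_\perp^TB(A^TB)^{-1}$. The singular values of $A^TB$ tend to one, and $\|A_\perp^TB\|\le\|AA^T-\Pi\|$. This proves the bound on $\theta_0$.

The function $G(u)=g(B^TAu)$ is bounded in $C^s$, and $\int_{|u|\le1}\nabla G\nabla G^T\succeq cI_m$ by (C3). Since $v_Q=\nabla G(u_Q)+O(n^{-\kappa_0})$, a Riemann sum gives
$$
\sum_{\text{all cells}}v_Qv_Q^T\succeq cnI_m. \tag{B.1}
$$
The coefficients in (2.2) are $1$, $-1$ and $J$ numbers of size $O(\tau)$. Hence $|W_Q|\le C$.

*Usable cells.* The subdensity of $U$ on the event $\{|Z|\le1\}$ lies between $c$ and $C$ on the unit ball, and $nh^m=1$. The probability that a given cell contains exactly $J+2$ retained observations, forming an admissible tuple, is therefore at least $c\tau^m$. By a union bound over tuples, a given cell is usable with probability at most $C\tau^m$. In the same way, a given observation belongs to an admissible tuple with probability at most $C\tau^m$.

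Deleting an observation affects the usability of at most one cell, and only if the observation belongs to an admissible tuple. By the Efron–Stein inequality, $N$ and the entries of $\sum_{\rm usable}v_Qv_Q^T$ have variances at most $Cn\tau^m$. With (B.1), this shows that
$$
N\asymp n\tau^m\qquad\text{and}\qquad\sum_{\rm usable}v_Qv_Q^T\succeq cNI_m
$$
with probability tending to one.

Now condition on which observations are retained and on their $U$-values. This fixes the selected tuples. The $Z_i$ are then independent, with densities bounded below on the unit ball, so their covariance matrices are at least $cI$. For every $m\times(p-m)$ matrix $H$, it follows that
$$
E(v_Q^THD_QZ)^2\ge c|H^Tv_Q|^2 .
$$
Thus the conditional mean of $\sum W_QW_Q^T$ is at least $cNI_q$. Its entries have conditional variances $O(N)$, which proves (A.2).

*Remainders.* The contrast $D_Q$ annihilates polynomials in $U$ of degree at most $k_0$. If $H$ is a function bounded in $C^t$, where $0<t\le k_0+1$, then
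$$
|D_QH(U)|\le Ch^t\tau^{\min(t,1)}. \tag{B.2}
$$
To see this, subtract the Taylor polynomial of degree $\lceil t\rceil-1$ at $u_Q$. The remainder is $O(h^t)$ on $Q$, and its increment over a distance $\delta$ is $O(h^t\tau^{\min(t,1)})$. The other coefficients in (2.2) are $O(\tau)$. For a merely bounded $H$, (B.2) holds with $t=0$.

By (2.1) and the mean value theorem, retained observations in $Q$ satisfy
$$
F(X)=G(U)+v_Q^T\Theta_0Z+e(X),\qquad |e(X)|\le Cn^{-\kappa_0s_0}|\theta_0| .
$$
Here we used $h+|\theta_0|\le Cn^{-\kappa_0}$. Hence
$$
r_Q=W_QD_QG(U)+W_QD_Qe,
$$
which is uniformly $o(1)$. The second term gives the middle term in (A.3).

For the first term, put $\bar z(u)=E(Z\mid U=u,|Z|\le1)$. This function is bounded, and by (C1) it is bounded in $C^\beta$ on the unit ball if $\beta>0$. The conditional mean of $W_QD_QG(U)$ is
$$
\operatorname{vec}\{v_Q(D_Q\bar z(U))^T\}\,D_QG(U),
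$$
which is $O(b_n)$ by (B.2). These terms are conditionally independent and are $O(h^s)$. Their average therefore differs from its conditional mean by $O_P(h^sN^{-1/2})=o_P(\rho_n)$. This proves (A.3). ∎

**Proof of Lemma 3.** Replace the sample by a Poisson process on $\mathcal X\times\mathbb R$ with intensity
$$
\frac{4n}{\operatorname{vol}(\mathcal X)}\prod\omega(x)\;\varphi\{y-F(x)\}.
$$
Its total mass is at least $2n$. With probability tending to one it has at least $n$ points, and $n$ of them chosen at random form a sample from the model. Any estimator thus yields a test between the two mixtures whose error probabilities sum to at most
$$
2\sup_{\mathcal P}P(\|\tilde\Pi-\Pi\|\ge\vartheta/2)+o(1).
$$
It suffices to show that the total variation distance between the two Poisson mixtures tends to zero.

Pass from $(\mathbb P_0,R_0)$ to $(\mathbb P_1,R_1)$ one colour at a time. The intermediate mixtures need not satisfy (1.1), since they are used only in the triangle inequality. There are $4^m$ steps.

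In one step, condition on the parameters of all the other colours, which have the same law on both sides. The patches of the current colour are then independent, and outside them the two processes have the same law. In one such patch, subtract the known part of the regression function from $y$. The intensity becomes
$$
\omega(x)\varphi\{y-R_\nu(x)\}\,\Gamma(dx)\,dy,
$$
where $\Gamma$ is a known measure with density at most $Cn$ and mass at most $C\mu$.

Relative to $\Gamma^j(dx)\,dy/j!$, a configuration of exactly $j$ points has density
$$
f_\nu^j=\mathbb E_\nu\Bigl[e^{-\int\omega\,d\Gamma}\prod_{i\le j}\omega(x_i)\varphi\{y_i-R_\nu(x_i)\}\Bigr].
$$
For $j\le K$, this is at least $c\prod_{i\le j}\varphi(y_i)e^{-|y_i|}$. Expand the exponential to order $K-j$. With $\Delta_0=0$, we obtain
$$
|f_0^j-f_1^j|\le C\Bigl\{\sum_{k=j}^K\int\Delta_k\,d\Gamma^{k-j}+\mu^{K+1-j}\Bigr\}\prod_{i\le j}\bar\varphi(y_i),
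$$
where the integral is over $x_{j+1},\dots,x_k$.

Now use $(\sqrt{f_0}-\sqrt{f_1})^2\le(f_0-f_1)^2/f_0$, the Cauchy–Schwarz inequality, and $\int\Delta_k^2d\Gamma^k\le C\mu^kd_k^2$. The integrals over $y$ are finite. Configurations of more than $K$ points have probability $O(\mu^{K+1})$. The squared Hellinger distance in the patch is therefore at most
$$
C\Bigl(\sum_{k=1}^K\mu^kd_k^2+\mu^{K+1}\Bigr).
$$

Squared Hellinger distance is subadditive over products, and there are $O(n/\mu)$ patches. By (A.4), the distance for one colour tends to zero, uniformly in the conditioning. Convexity of total variation and summation over the colours finish the proof. ∎

**Proof of Lemma 4.** For $k=1$, take $L_1=1$. For $k\ge2$, let
$$
\mathcal T=\Bigl\{(w_j)_{j\ne i}\in(0,\infty)^{k-1}:\ \prod_{j\ne i}\max(1,w_j)\le T\Bigr\},
$$
and define
$$
L_i(t)=\int_{\mathcal T}\prod_{j\ne i}\Bigl\{(t-t_j)^T(t_i-t_j)\,e^{-w_j|t_i-t_j|^2}\Bigr\}\,dw .
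$$
Property 1 and the identities $L_i(t_j)=0$ are immediate.

If $\mathsf N$ is a standard normal vector in $\mathbb R^m$, then
$$
ve^{-w|v|^2}=(2w)^{-1/2}E\bigl\{\mathsf N\sin(\sqrt{2w}\,\mathsf N^Tv)\bigr\}.
$$
By the addition formula, $\sin\{\lambda^T(t_i-t_j)\}$ has $\|\cdot\|_*\le2$ and depends continuously on $\lambda$ in this norm. Integrating in the Banach space $\mathcal A_k$, we find that each coordinate of $(t_i-t_j)e^{-w|t_i-t_j|^2}$ has norm at most $Cw^{-1/2}$. Each coefficient of $L_i$ therefore has norm at most
$$
C\int_{\mathcal T}\prod_{j\ne i}w_j^{-1/2}dw
\le CT^{1/2+\kappa}\Bigl\{\int_0^\infty w^{-1/2}\max(1,w)^{-1/2-\kappa}dw\Bigr\}^{k-1}.
$$
The last integral is finite, which proves property 2.

If $t_i$ coincides with another point, then $\epsilon_i=1$. Otherwise $\epsilon_i=P(w\notin\mathcal T)$, where the $w_j$ are independent exponential variables with rates $|t_i-t_j|^2$. Markov's inequality with exponent $m/2-\kappa$ gives
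$$
\epsilon_i\le CT^{-m/2+\kappa}\prod_{j\ne i}|t_i-t_j|^{-m+2\kappa}.
$$
The product is integrable over $(-2,2)^{mk}$, and property 3 follows. ∎

**Proof of Lemma 5.** We first solve a signed moment problem. Let $H_k\in\mathcal A_k$, $1\le k\le K$, be symmetric in the points, and put $H_0=0$. We claim that there are countably many weights $w_l\ge0$, measurable functions $|b_l(\xi)|\le1$, and functions $\omega_l$ with values in $[1-\eta,1+\eta]$, such that
$$
\sum_lw_lb_l(\xi)\prod_{i\le k}\omega_l(x_i)=H_k\quad(0\le k\le K),\qquad\sum_lw_l\le C_2\max_k\|H_k\|_* , \tag{B.3}
$$
where $C_2$ depends only on $K$ and $\eta$.

Choose representations of the $H_k$ with coefficient sums at most $2\|H_k\|_*$, and symmetrize each term. By linearity, it suffices to treat the case in which one $H_k$ is the symmetrization of $f_0(\xi)\prod_{i\le k}f_i(x_i)$, with $|f_i|\le1$, and all the others vanish.

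For $\lambda\in\mathbb R^{k+1}$, put
$$
\omega_\lambda=\lambda_0+\sum_{i=1}^k\lambda_if_i.
$$
The product $\prod_{i\le j}\omega_\lambda(x_i)$ is a homogeneous polynomial of degree $j$ in $\lambda$. Its coefficient of $\lambda_1\cdots\lambda_k$ vanishes for $j\ne k$. For $j=k$, it equals $k!$ times the symmetrization of $\prod f_i(x_i)$.

Take a fixed product grid, with $K+1$ points per coordinate, in the cube of centre $(1,0,\dots,0)$ and half-side $\eta/(K+1)$. At its points, $|\omega_\lambda-1|\le\eta$. By polynomial interpolation, the coefficient above is a fixed linear combination of the values on this grid, for all polynomials of degree at most $K$. Multiply this combination by $f_0(\xi)/k!$, and absorb the signs and $f_0$ into $b_l$. This proves (B.3).

We now iterate. Generation 0 consists of the single function $\omega=1$, with weight 1 and $b=0$. Suppose that generation $j$ has total weight $W_j$ and unsigned moments
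$$
\Omega_k^{(j)}=\sum_lw_l\prod_{i\le k}\omega_l(x_i).
$$
Then $\|\Omega_k^{(j)}\|_*\le2^KW_j$. Obtain generation $j+1$ from (B.3) with
$$
H_k=(\Lambda_k-1)\Omega_k^{(j)},\qquad \Lambda_0=1 .
$$
If $c_0\le(2^{K+1}C_2)^{-1}$, then $W_{j+1}\le W_j/2$. The total weight $W$ of all generations therefore lies in $[1,2]$.

Summing over the generations gives, for $0\le k\le K$,
$$
\sum_lw_lb_l(\xi)\prod_{i\le k}\omega_l(x_i)=(\Lambda_k-1)\sum_lw_l\prod_{i\le k}\omega_l(x_i).
$$
Put $\pi_l=w_l/W$ and $\pi_l(\xi)=\pi_l\{1+b_l(\xi)\}$. These numbers are nonnegative. The case $k=0$ shows that $\sum_l\pi_l(\xi)=1$, and the other cases are (A.5). ∎
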